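\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
{\LARGE\bf The shallow water limit of the free boundary}\\[6pt]
{\LARGE\bf Euler equations with a moving shoreline}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

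\vspace*{5mm}
\centerline{\bf\large Abstract}

\noindent We derive the Saint-Venant equations from the three-dimensional incompressible Euler equations with a free surface when the depth vanishes along a moving shoreline. Earlier justifications of this limit assume that the depth is bounded away from zero. For smooth data with a nondegenerate shoreline and a small aspect ratio $\ep$, we prove that the Euler flow exists on any compact time interval on which the Saint-Venant flow is regular. It has a complete expansion in powers of $\ep$, valid with derivatives up to the shoreline. The amplitudes of the wave and of the topography are arbitrary, and vorticity is allowed. The proof adapts Trakhinin's method for the compressible liquid, which combines the good unknown, an energy estimate based on the sign of the pressure gradient, and Nash--Moser iteration. The main additional tool is a div--curl estimate of arbitrary order in a thin wedge, with a leading constant that stays bounded as the wedge closes.

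\section{Introduction}\label{s1}

Let an ideal incompressible fluid lie, under gravity, over a fixed bottom $z=b(x')$, $x'\in\R^2$. Denote by $\ep$ the ratio of its typical depth to its typical horizontal size. In the usual shallow water units, the horizontal velocity $u$, the vertical velocity $w$ and the pressure $p$ satisfy
\begin{equation}\label{euler}
D_tu+\nabla'p=0,\qquad \ep^2D_tw+\partial_zp+1=0,\qquad \nabla'\cdot u+\partial_zw=0
\end{equation}
in $\Omega(t)=\{b(x')<z<b(x')+h^\ep(t,x')\}$, where $D_t=\partial_t+u\cdot\nabla'+w\partial_z$. The free surface moves with the fluid, and
\begin{equation}\label{bc}
p=0\quad\mbox{on the free surface},\qquad w=u\cdot\nabla'b\quad\mbox{on the bottom}.
\end{equation}
Setting $\ep=0$ and taking $u=\bar u(t,x')$, one formally obtains the Saint-Venant equations
\begin{equation}\label{sv}
\partial_th+\nabla'\cdot(h\bar u)=0,\qquad \partial_t\bar u+(\bar u\cdot\nabla')\bar u+\nabla'(h+b)=0.
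\end{equation}
We are interested in a lake with a shore. The wet region $\{h>0\}$ is then bounded and its boundary, the shoreline, is unknown. We assume that the shoreline is nondegenerate:
\begin{equation}\label{nondeg}
\nabla'h\neq0\qquad\mbox{on}\quad\partial\{h>0\}.
\end{equation}

System \eqref{sv} is the standard model for the run-up of waves on a beach, and it has well-known explicit solutions with a moving shoreline \cite{CG,Th}. Its rigorous derivation from \eqref{euler}, \eqref{bc} began with Ovsjannikov \cite{Ov} and Kano and Nishida \cite{KN}, who considered analytic data. Sobolev data were treated by Li \cite{Li}, Iguchi \cite{Ig}, and Alvarez-Samaniego and Lannes \cite{AL}, and vorticity was included by Castro and Lannes \cite{CL}; see the survey \cite{La20}. All these results assume $h\geq h_{\min}>0$, and so they do not apply to run-up.

For the limit equations alone the shoreline is well understood. Condition \eqref{nondeg} is the physical vacuum condition for a gas with adiabatic exponent two \cite{CS,JM,IT}. Lannes and M\'etivier \cite{LM} solved the one-dimensional shoreline problem with topography for \eqref{sv} and for the Green--Naghdi equations. Much less is available for \eqref{euler}, \eqref{bc}. The closest work is that of de Poyferr\'e \cite{dP}, who proved a priori estimates for small contact angles. His constants depend on a positive lower bound for the angle, whereas in the shallow water regime the angle is of order $\ep$. The existence theorems of Ming and Wang \cite{MW1,MW2} and of Huang, Li and Wang \cite{HLW} concern two-dimensional flows with surface tension. To our knowledge, neither a lifespan independent of $\ep$ nor the convergence to \eqref{sv} has been established for a flow with a shoreline. We prove both (Theorem \ref{main} and Corollary \ref{cor}).

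Our starting point is Trakhinin's treatment of the compressible liquid in vacuum \cite{Tr}. There the linearized equations are written for the good unknown of Alinhac \cite{Al}, and the terms that vanish on exact solutions are left to the Nash--Moser iteration. The sign of the normal derivative of the pressure then turns the boundary term into a positive energy for the displacement of the surface. No ellipticity of the boundary conditions with respect to the surface is needed. The last feature is decisive for us, since the Dirichlet--Neumann operator degenerates both at the shoreline and as $\ep\to0$. The energy identity sees neither degeneration, and its growth rate is independent of $\ep$. For smooth fluid domains, Nash--Moser methods were applied to the incompressible problem in \cite{Lind,La05,AL}.

We do not try to make the higher estimates uniform in $\ep$. An approximate solution can be constructed with an error $O(\ep^N)$ for any $N$, so a fixed negative power of $\ep$ does no harm. This principle is familiar from other singular limits \cite{Gu,TZ}. What must be avoided is a negative power of $\ep$ in the exponent of Gronwall's inequality. As in \cite{dP}, we differentiate the equations in time and recover space derivatives from an elliptic system. The curl of the unknown is a time integral of its full gradient, so the leading constant of the elliptic estimate does enter the exponent. Lemma \ref{divcurl} shows that this constant is bounded as $\ep\to0$, for derivatives of any order.

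In Section \ref{s2} we pass to a fixed domain, state the main theorem, and derive the basic estimate for the linearized problem. Section \ref{s3} contains the div--curl lemma and the tame estimate. In Section \ref{s4} we construct the approximate solution and correct it to an exact one. In Section \ref{s5} we apply the same iteration to the limit system, which provides regular solutions of \eqref{sv} for general topography.

\section{Main theorem and basic estimate for the linearized problem}\label{s2}

Let $b\in C^\infty(\R^2)$, and let $\cO\subset\R^2$ be a bounded connected open set with smooth boundary. We are given a velocity $u_0\in C^\infty(\overline\cO;\R^2)$ and a depth $h_0\in C^\infty(\overline\cO)$ with
\begin{equation}\label{h0}
h_0>0\quad\mbox{in }\cO,\qquad h_0=0,\quad\nabla h_0\neq0\quad\mbox{on }\partial\cO.
\end{equation}

\begin{definition}
A \emph{regular solution} of \eqref{sv} on $[0,T]$ is a map $X\in C^\infty([0,T]\times\overline\cO;\R^2)$ such that each $X(t,\cdot)$ is an embedding and, with $J=\det DX$,
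\begin{equation}\label{svl}
(DX)^\T X_{tt}+\nabla\bigl(h_0/J+b(X)\bigr)=0,\qquad X|_{t=0}={\rm id},\quad X_t|_{t=0}=u_0.
\end{equation}
The Eulerian unknowns are given by $h(t,X)=h_0/J$ and $\bar u(t,X)=X_t$.
\end{definition}

To fix the free surface, the wet bottom and the shoreline at the same time, we label the particles of the three-dimensional flow by the points of
\[
\cD=\{(y,y_3):\ y\in\cO,\ 0<y_3<h_0(y)\}.
\]
Its faces are $B=\{y_3=0\}$ and $S=\{y_3=h_0(y)\}$. Functions on either face are regarded as functions of $y$. We put $Q_T=[0,T]\times\overline\cD$ and write $v=(v',v_3)$ for vectors in $\R^3$. The initial position of a particle is $\iota(y,y_3)=(y,b(y)+y_3)$. Its initial velocity $v_0$ is
\begin{equation}\label{v0}
v_0'=u_0(y)+\ep u_1(y,y_3),\qquad v_{0,3}=v_0'\cdot\nabla b-\int_0^{y_3}\dv_yv_0'(y,\tau)\,d\tau,
\end{equation}
where $u_1\in C^\infty(\overline\cD;\R^2)$ is arbitrary. The second formula expresses incompressibility and the condition on the bottom. The scaling of the shear $\ep u_1$ is that of \cite{CL}: the physical vorticity is bounded.

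Let $\eta(t,y,y_3)$ be the position of a particle at time $t$, and set
\[
F=D\eta,\qquad G={\rm diag}(1,1,\ep^2),\qquad \vartheta=(D\iota)^\T Gv_0 .
\]
For the unknown $U=(\eta,\varphi)$, with $\varphi$ scalar, we define $P^\ep(U)=(P_1,P_2,P_3,P_4)$ by
\begin{equation}\label{P}
\begin{aligned}
P_1&=F^\T G\eta_t-\nabla\varphi-\vartheta, & P_2&=\det F-1,\\
P_3&=\bigl(\eta_3-b(\eta')\bigr)\big|_B, & P_4&=\bigl(\varphi_t-\tfrac12G\eta_t\cdot\eta_t+\eta_3\bigr)\big|_S .
\end{aligned}
\end{equation}
Our problem is
\begin{equation}\label{prob}
P^\ep(U)=0,\qquad U|_{t=0}=(\iota,0).
\end{equation}
This is Weber's form of \eqref{euler}, \eqref{bc}. Indeed, with $p=\frac12G\eta_t\cdot\eta_t-\eta_3-\varphi_t$ we have, for every $U$,
\begin{equation}\label{press}
\partial_tP_1=F^\T(G\eta_{tt}+e_3)+\nabla p,\qquad P_4=-p|_S,
\end{equation}
and $P_1|_{t=0}=0$ means that $\eta_t|_{t=0}=v_0$. A regular solution of \eqref{sv} gives a solution $U_0=(\eta_0,\varphi_0)$ of \eqref{prob} with $\ep=0$:
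\begin{equation}\label{U0}
\eta_0=\bigl(X,\ b(X)+y_3/J\bigr),\qquad \varphi_0=\int_0^t\bigl(\tfrac12|X_t|^2-b(X)-h_0/J\bigr)\,d\tau .
\end{equation}
Its pressure is hydrostatic, $p_0=(h_0-y_3)/J$.

\begin{theorem}\label{main}
Let $b,h_0,u_0,u_1$ be smooth, and let \eqref{h0} hold.

{\rm(i)} System \eqref{sv} has a regular solution on some interval $[0,T]$, $T>0$.

{\rm(ii)} Let $X$ be a regular solution on an interval $[0,T]$ of any length. There are $U_1,U_2,\ldots\in C^\infty(Q_T)$ with the following property. For all integers $m\geq12$ and $K\geq1$ there are $\ep_0,C>0$ such that, for $0<\ep\leq\ep_0$, problem \eqref{prob} has a unique solution $U^\ep\in C^m(Q_T)$, and
\begin{equation}\label{expansion}
\Bigl\|U^\ep-\sum_{i=0}^{K-1}\ep^iU_i\Bigr\|_{C^m(Q_T)}\leq C\ep^K .
\end{equation}
If $u_1=0$, then $U_i=0$ for odd $i$.
\end{theorem}

\begin{corollary}\label{cor}
For small $\ep$, the function $U^\ep$ defines a classical solution of \eqref{euler}, \eqref{bc} on $[0,T]$. Put $\sigma=1$ in general and $\sigma=2$ if $u_1=0$. Extend $h^\ep$ and $h$ by zero, and extend $\bar u$ smoothly. Then, for $0\leq t\leq T$,
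\[
\sup_{\R^2}|h^\ep-h|+\sup_{\Omega(t)}\bigl(|u-\bar u|+|p-(b+h-z)|\bigr)\leq C\ep^\sigma .
\]
The two shorelines, parametrized by $\partial\cO$, differ by $O(\ep^\sigma)$ in $C^m([0,T]\times\partial\cO)$.
\end{corollary}

\begin{proof}
The map $\eta(t,\cdot)$ is $C^1$-close to the embedding $\eta_0(t,\cdot)$, so it is an embedding. The function $\eta_3-b(\eta')$ vanishes on $B$ and increases with $y_3$, so the fluid lies above the bottom. The maps $\eta'|_B$ and $\eta'|_S$ are embeddings of $\overline\cO$ that agree on $\partial\cO$, and therefore have the same image. Thus the fluid fills the region between two graphs over this image. The estimates follow from \eqref{expansion} with $K=\sigma$, since $h$ and $\bar u$ are Lipschitz.
\end{proof}

\begin{remark}
The new assertion is (ii). Part (i) differs from the results of \cite{CS,JM,IT} only by the force $-\nabla b$, and we prove it to make the theorem unconditional. In (ii) the time $T$ need not be small. For example, if $b=|x'|^2/2$ and $h_0=(1-|y|^2)/2$, then $X=y+c(t)$ with $\ddot c+c=0$ is one of Thacker's solutions \cite{Th}, and it is regular for all times.
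\end{remark}

\begin{remark}
The number $\ep_0$ depends on $m$. This is to be expected, because at an edge of angle $\omega$ the pressure generally contains the power $\pi/(2\omega)$ of the distance to the edge. The theorem says nothing about times after the Saint-Venant flow has broken, or about shorelines that violate \eqref{nondeg}.
\end{remark}

We now linearize $P^\ep$ at a basic state $U$, which need not be a solution. For a perturbation $V=(\xi,\dot\varphi)$ we introduce the good unknowns
\begin{equation}\label{good}
Y=F^{-1}\xi,\qquad \phi=\dot\varphi-G\eta_t\cdot\xi .
\end{equation}
We write $\Curl g=Dg-(Dg)^\T$ and
\[
M=F^\T GF,\quad W=\Curl\vartheta,\quad c=\partial_3\bigl(\eta_3-b(\eta')\bigr)\big|_B,\quad a=-\partial_3p|_S,\quad Y_N=(Y_3-\nabla h_0\cdot Y')|_S .
\]

\begin{lemma}\label{lin}
For $\ep\geq0$ we have $(P^\ep)'(U)V=\cL(U)V+R(P^\ep(U),Y)$, where
\begin{align}
\cL(U)V&=\bigl(MY_t+WY-\nabla\phi,\ \ \dv Y,\ \ cY_3|_B,\ \ \phi_t|_S+aY_N\bigr),\label{Le}\\
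R(P,Y)&=\bigl((\Curl P_1)Y,\ \ \dv(P_2Y),\ \ \nabla P_3\cdot Y'|_B,\ \ (\partial_tP_1\cdot Y+\nabla P_4\cdot Y')|_S\bigr).\label{R}
\end{align}
\end{lemma}

\begin{proof}
The variation of $P_1$ is
\[
F^\T G\xi_t-F_t^\T G\xi-\nabla\phi=MY_t+(F^\T GF_t-F_t^\T GF)Y-\nabla\phi,
\]
and the matrix in parentheses equals $\Curl(F^\T G\eta_t)=W+\Curl P_1$. By Piola's identity the variation of $P_2$ is $\dv(Y\det F)$. That of $P_3$ is $\nabla(\eta_3-b(\eta'))\cdot Y$. By \eqref{press}, that of $P_4$ is
\[
\phi_t+(G\eta_{tt}+e_3)\cdot\xi=\phi_t+(\partial_tP_1-\nabla p)\cdot Y .
\]
Finally, $-\nabla p\cdot Y=aY_N+\nabla P_4\cdot Y'$ on $S$.
\end{proof}

As in \cite{Al,Tr}, we leave $R$ to the iteration and study the effective problem $\cL(U)V=(f_1,f_2,f_3,f_4)$. We assume that
\begin{equation}\label{H1}
\|U-U_0\|_{C^3(Q_T)}\leq L\ep
\end{equation}
for some constant $L$, and that $\ep>0$ is small. Then $a$ and $c$ are equal to $1/J+O(\ep)$. In particular, the sign condition $a>0$ holds up to the shoreline.

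The last three source terms are removed by subtracting from $(Y,\phi)$ the functions
\begin{equation}\label{lift}
Y^\flat=\Bigl(0,\ 0,\ f_3/c+\int_0^{y_3}f_2\,d\tau\Bigr),\qquad \phi^\flat(t,y)=\int_0^t(f_4-aY_N^\flat)\,d\tau .
\end{equation}
The first one is then replaced by $f=f_1-MY^\flat_t-WY^\flat+\nabla\phi^\flat$.

Next we restore the true proportions of the domain. The \emph{thin variables} are $x=(y,\ep y_3)$, and they range over $\cD_\ep=\{0<x_3<\ep h_0(x_1,x_2)\}$. With $E={\rm diag}(1,1,\ep)$ we replace
\[
(Y,\ f,\ M,\ W,\ a)\qquad\mbox{by}\qquad (EY,\ E^{-1}f,\ E^{-1}ME^{-1},\ E^{-1}WE^{-1},\ a/\ep)
\]
and keep the same letters. The problem becomes
\begin{equation}\label{red}
MY_t+WY-\nabla\phi=f,\quad\dv Y=0\quad\mbox{in }\cD_\ep,\qquad Y_3|_B=0,\qquad \phi_t|_S+aY_N=0,
\end{equation}
where now $Y_N=(Y_3-\ep\nabla h_0\cdot Y')|_S$.

The new $M$ equals $\widehat F^\T\widehat F$ with $\widehat F=EFE^{-1}$. The only entries of $\widehat F$ that carry a factor $\ep^{-1}$ are those of $\ep^{-1}\partial_{y_3}\eta'$. They and their time derivatives are bounded by \eqref{H1}, because $\eta_0'$ does not depend on $y_3$. Also $\det\widehat F=1+O(\ep)$. The new $W$ is bounded because $\vartheta=(u_0(y),0)+O(\ep)$ in $C^1(\overline\cD)$. Hence
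\begin{equation}\label{unif}
C^{-1}I\leq M\leq CI,\qquad |M_t|+|W|\leq C,\qquad a\geq C^{-1},\qquad |a_t|\leq Ca .
\end{equation}
The matrix $W$ is antisymmetric and does not depend on $t$.

Throughout the paper, $C$ denotes constants independent of $\ep$. The letter $\Lambda$ denotes quantities of the form $C\ep^{-\kappa}$, where \emph{the exponent $\kappa$ depends only on the number of derivatives considered}. In particular, $\kappa$ does not depend on $L$. Passing between $\cD$ and $\cD_\ep$ costs a factor $\Lambda$, so the Sobolev, trace and Poincar\'e inequalities hold in $\cD_\ep$ with constants $\Lambda$. We write $\|\cdot\|_s$ for the norm of $H^s(\cD_\ep)$, and $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2(\cD_\ep)$.

Let $\mathcal V$ be the Hilbert space of fields $Z\in L^2(\cD_\ep)$ for which there is $Z_N\in L^2(\cO)$ with
\[
(Z,\nabla\chi)=\int_\cO Z_N\,\chi|_S\,dy\qquad\mbox{for all }\chi\in H^1(\cD_\ep).
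\]

\begin{theorem}\label{basic}
Let \eqref{H1} hold, and let $f\in H^1(0,T;L^2)$ with $f|_{t=0}=0$. Then \eqref{red} has a solution $Y\in L^\infty(0,T;\mathcal V)$, $\phi\in L^\infty(0,T;H^1)$ with zero initial data such that
\begin{equation}\label{energy}
(MY_t,Y_t)+\int_\cO aY_N^2\,dy\leq C\int_0^t\|f_t\|^2\,d\tau .
\end{equation}
Every $C^2$ solution with zero initial data satisfies \eqref{energy}.
\end{theorem}

\begin{proof}
Differentiation of \eqref{red} in time gives the weak formulation
\begin{equation}\label{weak}
\bigl(\partial_t(MY_t)+WY_t-f_t,\ Z\bigr)+\int_\cO aY_NZ_N\,dy=0,\qquad Z\in\mathcal V,
\end{equation}
with $Y=Y_t=0$ at $t=0$. Let $E_0$ be the left-hand side of \eqref{energy}. The choice $Z=Y_t$ gives
\[
\frac{d}{dt}E_0=-(M_tY_t,Y_t)+\int_\cO a_tY_N^2\,dy+2(f_t,Y_t),
\]
and \eqref{energy} follows from \eqref{unif}. The computation applies to $C^2$ solutions and to Galerkin approximations in $\mathcal V$. A weak limit of the latter solves \eqref{weak}.

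Integrate \eqref{weak} in time. The fields with $Z_N=0$ form the orthogonal complement of $\nabla H^1$, so $MY_t+WY-f=\nabla\phi$ for some $\phi\in H^1$. Then $\phi|_S+\int_0^taY_N\,d\tau$ is orthogonal to all $Z_N$. Every function in $L^2(\cO)$ with zero mean is such a $Z_N$, as one sees by solving a Neumann problem. Hence this expression is constant in $y$, and we normalize $\phi$ to make it zero.
\end{proof}

\section{Tame estimate in the thin domain}\label{s3}

One space derivative of the solution will cost two time derivatives. We therefore give $\partial_t^j\partial^\alpha$ the weight $j+2|\alpha|$. For functions on $Q_T$ or on $[0,T]\times\overline\cO$, and for $\theta\geq1$, we set
\[
|v|_{k,\theta}=\max_{j+2|\alpha|\leq k}\theta^{-j-2|\alpha|}\sup|\partial_t^j\partial^\alpha v|,\qquad |v|_k=|v|_{k,1}.
\]
Let $\mathcal C^k$ be the space of functions whose derivatives of weight at most $k$ are continuous. Such a function \emph{vanishes in the past} if its extension by zero to $t<0$ has the same regularity. We have $|vw|_{k,\theta}\leq C|v|_{k,\theta}|w|_{k,\theta}$, and composition with a smooth function preserves boundedness in $|\cdot|_{k,\theta}$. Here and below, $C$ and $\Lambda$ do not depend on $\theta$.

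We state the tame estimate for a basic state of frequency at most $\theta$, which is the form needed in the iteration.

\begin{theorem}\label{tame}
Let $k\geq14$ and $\theta\geq1$. Suppose that $U$ satisfies \eqref{H1} and
\begin{equation}\label{H2}
|\partial^\gamma U|_{k,\theta}\leq L\qquad\mbox{for all space-time derivatives of order }|\gamma|\leq3 .
\end{equation}
Let $\ep$ be small in terms of $k$ and $L$. Then for every $\mathbf f=(f_1,\ldots,f_4)\in\mathcal C^k$ vanishing in the past, the equation $\cL(U)V=\mathbf f$ has a solution $V\in\mathcal C^{k-12}$ vanishing in the past, and
\begin{equation}\label{tameest}
|V|_{k-12,\theta}\leq\Lambda\,\theta^{12}\,|\mathbf f|_{k,\theta}.
\end{equation}
\end{theorem}

We use the classical regularity theorem for the Laplacian near an edge \cite{Da,MR}; see also \cite[Section 3]{dP}. We need it only for fixed $\ep$, with no information on the constants.

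\begin{proposition}\label{edge}
Let $s\geq1$ be an integer. Consider a bounded domain in $\R^3$ whose boundary consists of two smooth faces that meet along smooth closed curves, at interior angles in $(0,\pi/(2s))$. Let $\chi\in H^1$ be a variational solution of $\Delta\chi=g\in H^{s-1}$. Suppose that $\chi$ has Neumann data of class $H^{s-1/2}$ on each face, or such data on one face and zero Dirichlet data on the other. Then $\chi\in H^{s+1}$, with the corresponding estimate.
\end{proposition}

The quantitative information comes from the next lemma. A field on $\cD_\ep$ is called \emph{tangent} if its normal component vanishes on both faces. For a symmetric matrix function $M$ put
\[
r_s(Z)=\sum_{|\alpha|=s-1}\Bigl(|\dv\partial^\alpha Z|+\bigl|M\,D\partial^\alpha Z-(M\,D\partial^\alpha Z)^\T\bigr|\Bigr),\qquad \cR_s(Z)=\|r_s(Z)\| .
\]
No derivative falls on $M$ in this expression.

\begin{lemma}\label{divcurl}
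Let $s\geq1$, and let $M$ be measurable and symmetric with $C_0^{-1}I\leq M\leq C_0I$. If $\ep$ is small in terms of $s$ and $C_0$, then every tangent field $Z\in H^s(\cD_\ep)$ satisfies
\begin{equation}\label{dc}
\|D^sZ\|\leq C\,\cR_s(Z)+\Lambda\|Z\|_{s-1},
\end{equation}
with $C$ independent of $\ep$.
\end{lemma}

\begin{proof}
\emph{Step 1: algebraic inequalities.} Let $Q$ be a $3\times3$ matrix and $\widetilde Q=M^{1/2}QM^{-1/2}$. Since $\tr(Q^2)=|\widetilde Q|^2-\frac12|\widetilde Q-\widetilde Q^\T|^2$, we have
\begin{equation}\label{alg1}
\tr(Q^2)\geq C^{-1}|Q|^2-C|MQ-(MQ)^\T|^2 .
\end{equation}
If $Q=v\otimes e_3$, then $\tr Q=v_3$, and the antisymmetric part of $MQ$ controls $(Mv)_1$ and $(Mv)_2$. These three quantities control $v$, because $Mv\cdot v\geq C_0^{-1}|v|^2$. Thus for any $Q$ the third column is bounded by the first two, the trace, and the antisymmetric part of $MQ$. Applying this repeatedly to $Q=D\partial^\alpha Z$, we get
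\begin{equation}\label{alg2}
|D^sZ|\leq C\sum_{|\alpha|=s,\ \alpha_3=0}|\partial^\alpha Z|+Cr_s(Z).
\end{equation}

\emph{Step 2: localization.} Take a partition of unity on $\overline\cD$ that does not depend on $\ep$. We require each support either to meet at most one face, or to lie in a small neighborhood of a point of the edge. In the thin variables, the derivatives of the cutoff functions contribute only to the last term in \eqref{dc}. Near $S$ we use the coordinates $(y,x_3-\ep h_0(y))$. Near the edge we use $(h_0(y),\tau(y),x_3)$, where $\tau$ is a coordinate along $\partial\cO$. These changes of variables and their inverses have derivatives bounded uniformly in $\ep$. If $Z$ is transformed as a vector field and $M$ as a metric, then $\cR_s$ is preserved up to a factor $C$ and lower-order terms. So it suffices to prove
\begin{equation}\label{model}
\|D^sZ\|\leq C\cR_s(Z)
\end{equation}
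for tangent fields with bounded support in $\R^3$, in a half-space bounded by $\{x_3=0\}$, and in the wedge $\{0<x_3<\ep x_1\}$.

\emph{Step 3: the case $s=1$.} In all three domains the classical identity (cf.\ \cite{Gr})
\[
\int\bigl((\dv Z)^2-\tr((DZ)^2)\bigr)\,dx=0
\]
holds. Indeed, the integrand is invariant under linear changes of variables, so the wedge may be replaced by a right-angled one. Reflection across the faces then gives a field in $H^1(\R^3)$, for which we can integrate by parts. This identity and \eqref{alg1} give \eqref{model} for $s=1$.

In the whole space and in the half-space, horizontal derivatives of $Z$ are again tangent. There \eqref{model} follows for all $s$ from the case $s=1$ and \eqref{alg2}.

\emph{Step 4: the wedge.} We use induction on $s$. Let $s\geq2$. The field $\partial_2Z$ is tangent, so
\begin{equation}\label{d2}
\|D^{s-1}\partial_2Z\|\leq C\cR_s(Z).
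\end{equation}
It remains to estimate the gradient of $\zeta=\partial_1^{s-1}Z$, which is not tangent. Put $\{f,g\}=\partial_1f\,\partial_3g-\partial_3f\,\partial_1g$. If $f,g\in H^1$ have bounded support, and $f$ vanishes on one face and $g$ on the other, then $\int\{f,g\}\,dx=0$. This follows by approximating them with smooth functions that vanish near the respective faces.

The function $\zeta_3$ vanishes on $\{x_3=0\}$. The function
\[
\psi=(\partial_1+\ep\partial_3)^{s-1}(\ep Z_1-Z_3)
\]
vanishes on $\{x_3=\ep x_1\}$, because $\partial_1+\ep\partial_3$ is tangent to that face. Since $\{\zeta_3,\zeta_3\}=0$, we obtain
\[
\int\{\ep^{-1}(\psi+\zeta_3),\ \zeta_3\}\,dx=0 .
\]
The terms of order $\ep^{-1}$ in the first argument cancel:
\begin{align*}
\ep^{-1}(\psi+\zeta_3)&=\partial_1^{s-1}Z_1-(s-1)\partial_1^{s-2}\partial_3Z_3+\ep\,\mathsf p(D)Z\\
&=s\,\zeta_1+(s-1)\partial_1^{s-2}(\partial_2Z_2-\dv Z)+\ep\,\mathsf p(D)Z .
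\end{align*}
Here $\mathsf p(D)$ is homogeneous of order $s-1$ and has bounded constant coefficients. With \eqref{d2} this gives
\begin{equation}\label{minor}
\Bigl|\int\{\zeta_1,\zeta_3\}\,dx\Bigr|\leq C\|D^sZ\|\bigl(\cR_s(Z)+\ep\|D^sZ\|\bigr).
\end{equation}

The expression $(\dv\zeta)^2-\tr((D\zeta)^2)$ is twice the sum of the three principal $2\times2$ minors of $D\zeta$. One of them is $\{\zeta_1,\zeta_3\}$. In the other two, each product contains a component of $\partial_2\zeta$, which is controlled by \eqref{d2}. Since $\cR_s(Z)\leq C\|D^sZ\|$, inequality \eqref{alg1} shows that $\|D\zeta\|^2$ is also bounded by the right-hand side of \eqref{minor}. Finally, \eqref{alg2} and \eqref{d2} give $\|D^sZ\|\leq C\|D\zeta\|+C\cR_s(Z)$. For small $\ep$ we obtain \eqref{model}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
By \eqref{H1} and \eqref{H2}, the coefficients $F^{\pm1}$, $\eta_t$, $M$, $a^{\pm1}$, $c^{-1}$ and their first derivatives are bounded in $|\cdot|_{k,\theta}$. The bound is $C$ in the original variables and $\Lambda$ in the thin ones. The reduction \eqref{lift} gives $|f|_{k-2,\theta}\leq\Lambda\theta^2|\mathbf f|_{k,\theta}$. Put $k'=k-2$ and normalize $f$ so that $|f|_{k',\theta}\leq1$. We shall prove that the solution of Theorem \ref{basic} satisfies
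\begin{equation}\label{goal}
\sup_t\|\partial_t^jY\|_s\leq\Lambda\theta^{j+2s},\qquad j+2s\leq k'.
\end{equation}

\emph{Time derivatives.} We work with the Galerkin approximations, which vanish in the past, and then pass to the limit. Write $Y^{(j)}=\partial_t^jY$ and
\[
E_j=(MY^{(j+1)},Y^{(j+1)})+\int_\cO a\,(Y_N^{(j)})^2\,dy,\qquad \rho_j=\partial_t^j(aY_N)-aY_N^{(j)} .
\]
We claim that $E_j\leq\Lambda\theta^{2j+2}$ for $j\leq k'-1$. For $j=0$ this is \eqref{energy}. Assume it for smaller indices. Differentiate \eqref{weak} $j$ times and take $Z=Y^{(j+1)}$. The term with $W$ vanishes, and we find
\begin{multline*}
\frac d{dt}\Bigl(E_j+2\int_\cO\rho_jY_N^{(j)}dy\Bigr)=(2j+1)\Bigl(\int_\cO a_t(Y_N^{(j)})^2dy-(M_tY^{(j+1)},Y^{(j+1)})\Bigr)\\
+(g_j,Y^{(j+1)})+\int_\cO\tilde g_jY_N^{(j)}dy .
\end{multline*}
Here $g_j$ is a linear combination of $\partial_t^{j+1}f$ and the products $\partial_t^iM\,Y^{(j+2-i)}$, and $\tilde g_j$ is a linear combination of the products $\partial_t^ia\,Y_N^{(j+1-i)}$, with $2\leq i\leq j+1$. For $i\geq1$ we have $|\partial_t^iM|+|\partial_t^ia|\leq\Lambda\theta^{i-1}$. So the $L^2$ norms of $g_j$, $\tilde g_j$ and $\rho_j$ are at most $\Lambda\theta^{j+1}$. By \eqref{unif},
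\[
E_j(t)\leq C\int_0^tE_j\,d\tau+\Lambda\theta^{2j+2}.
\]
Gronwall's lemma proves the claim, and with it \eqref{goal} for $s=0$.

From now on let $s\geq1$, $2s\leq k'$, and assume \eqref{goal} for smaller values of $s$.

\emph{The boundary datum.} The function $q=-\phi_t$ satisfies
\[
\nabla q=f_t-\partial_t(MY_t)-WY_t,\qquad q|_S=aY_N .
\]
The induction hypothesis, the bound for $E_j$ and Poincar\'e's inequality give
\begin{equation}\label{q}
\|\partial_t^jq\|_l+\|\partial_t^j(q/a)\|_l\leq\Lambda\theta^{j+2l},\qquad 1\leq l\leq s,\quad j+2l\leq k'.
\end{equation}
For the terms of $q/a$ in which all space derivatives fall on $1/a$, we have used the bound for $\nabla(1/a)$ in $|\cdot|_{k,\theta}$.

\emph{Regularity for fixed $\ep$.} Let $\mathcal T^s$ be the space of tangent divergence-free fields of class $H^s$, and let $\Pi$ be the orthogonal projector of $L^2$ onto $\mathcal T^0$. By Proposition \ref{edge}, $\Pi$ is bounded on $H^s$.

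Consider the operators $\Pi M_\tau$ on $\mathcal T^s$, where $M_\tau=(1-\tau)I+\tau M$ and $0\leq\tau\leq1$. They are coercive in $L^2$, and $\Curl(\Pi M_\tau Z)=\Curl(M_\tau Z)$. By Lemma \ref{divcurl} and interpolation they are bounded below on $\mathcal T^s$, uniformly in $\tau$. The method of continuity shows that $\Pi M$ is invertible on $\mathcal T^s$, as it is on $\mathcal T^0$.

Let $H$ be the harmonic gradient with the same normal trace as $Y$. Since $Y_N=(q/a)|_S$, Proposition \ref{edge} and \eqref{q} show that $\partial_t^jH\in L^\infty(0,T;H^s)$ for $j+2s\leq k'$. The field $\Xi=\Pi MY$ satisfies
\[
\Xi_t=\Pi\bigl((M_t-W)Y+f\bigr),\qquad Y=H+(\Pi M)^{-1}(\Xi-\Pi MH),\qquad\Xi|_{t=0}=0 .
\]
This is a linear ordinary differential equation for $\Xi$ with bounded coefficients, both in $\mathcal T^0$ and in $\mathcal T^s$. By uniqueness in $\mathcal T^0$, its solution lies in $\mathcal T^s$. Differentiating the equation, we conclude that $\partial_t^jY\in L^\infty(0,T;H^s)$ for $j+2s\leq k'$.

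\emph{Space derivatives.} Choose a smooth function $\chi(y)$ that equals $1$ near $\partial\cO$ and is supported where $\nabla h_0\neq0$. The field
\[
\nu=\Bigl(-\frac{\chi\nabla h_0}{\ep|\nabla h_0|^2},\ \frac{(1-\chi)x_3}{\ep h_0}\Bigr)
\]
satisfies $\nu_3|_B=0$ and $\nu_N=1$, and its derivatives are bounded by $\Lambda$. Hence $\partial_t^j(Y-\nu q/a)$ is tangent. Lemma \ref{divcurl}, estimate \eqref{q} and the induction hypothesis yield
\begin{equation}\label{ell}
\|D^sY^{(j)}\|\leq C\cR_s(Y^{(j)})+\Lambda\theta^{j+2s}.
\end{equation}
By \eqref{red}, $\dv Y=0$ and
\begin{equation}\label{curl}
\Curl(MY)=\int_0^t\Curl\bigl((M_t-W)Y+f\bigr)\,d\tau .
\end{equation}
Apply $s-1$ space derivatives to \eqref{curl}. The terms that contain fewer than $s$ derivatives of $Y$ are bounded by $\Lambda\theta^{2s}$. In the remaining terms the coefficients are not differentiated, so \eqref{unif} applies. Together with \eqref{ell} we obtain
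\[
\|D^sY(t)\|\leq C\int_0^t\|D^sY\|\,d\tau+\Lambda\theta^{2s}.
\]
Since $C$ is independent of $\ep$, Gronwall's lemma gives \eqref{goal} for $j=0$.

For $j\geq1$ we also apply $\partial_t^j$ to \eqref{curl}. This bounds $\cR_s(Y^{(j)})$ by terms of total weight at most $j+2s$, each with fewer than $j$ time derivatives or fewer than $s$ space derivatives of $Y$. Induction on $j$ and \eqref{ell} complete the proof of \eqref{goal}.

Finally, we use \eqref{goal}, \eqref{q}, the formula $\phi=-\int_0^tq\,d\tau$ and the embedding $H^2\subset C^0$. They show that $Y,\phi\in\mathcal C^{k'-5}$ vanish in the past and that $|(Y,\phi)|_{k'-5,\theta}\leq\Lambda\theta^4$. Undoing the normalization, \eqref{lift} and \eqref{good}, we get \eqref{tameest}.
\end{proof}

\section{Approximate solution and Nash--Moser iteration}\label{s4}

To start the iteration we need an approximate solution whose error is $O(\ep^N)$ and vanishes in the past. We first construct a formal expansion and then adjust its time derivatives at $t=0$.

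\paragraph{The formal expansion.}
We use a theorem of Baouendi and Goulaouic \cite{BG}. Let
\[
\mathcal W=\{\phi:\ h_0^{1/2}\phi,\ h_0^{1/2}\nabla\phi\in L^2(\cO)\},\qquad \mathcal W^l=\{\phi\in H^{l+1}(\cO):\ h_0\phi\in H^{l+2}(\cO)\}.
\]
Then $C_0^\infty(\cO)$ is dense in $\mathcal W$, and $\mathcal W\subset L^2(\cO)$. If $A$ is a smooth positive definite matrix on $\overline\cO$, the operator
\[
\mathcal A\phi=h_0\phi-\dv(h_0A^{-1}\nabla\phi)
\]
is an isomorphism of $\mathcal W$ onto $\mathcal W'$, and of $\mathcal W^l$ onto $H^l(\cO)$ for each integer $l\geq0$.

\begin{lemma}\label{lin2d}
Let the matrix $A=A^\T>0$ and the functions $J>0$ and $g$ be smooth on $[0,T]\times\overline\cO$, and let $W_0=\Curl u_0$. Then the system
\begin{equation}\label{2d}
AY'_t+W_0Y'=\nabla\phi,\qquad J\phi_t-\dv(h_0Y')=g
\end{equation}
has a solution in $C^\infty([0,T]\times\overline\cO)$ with zero initial data. It vanishes in the past if $g$ does.
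\end{lemma}

\begin{proof}
The system determines the Taylor series of $(Y',\phi)$ at $t=0$. By Borel's lemma there is a smooth $\phi$ with this series. We subtract it, together with the corresponding solution $Y'$ of the first equation. So we may assume that $g$ vanishes in the past.

We use Galerkin's method for $\phi$, with basis functions in $C_0^\infty(\cO)$, and solve the first equation exactly. Multiply the first equation by $h_0Y'$ and the second by $\phi$. After integration the terms with space derivatives cancel. The same happens after differentiation in time, and we obtain bounds for all the energies
\begin{equation}\label{en2d}
\int_\cO\bigl(h_0A\,\partial_t^jY'\cdot\partial_t^jY'+J(\partial_t^j\phi)^2\bigr)\,dy .
\end{equation}
In the limit we have a solution, and the first equation shows that $\phi\in C^\infty([0,T];\mathcal W)$.

Let $\Gamma_t=-A^{-1}W_0\Gamma$ and $\Gamma|_{t=0}=I$. The first equation gives
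\[
Y_t'=A^{-1}\nabla\phi+\int_0^t\mathcal K(t,\tau)\nabla\phi(\tau)\,d\tau,\qquad \mathcal K(t,\tau)=\Gamma_t(t)\Gamma(\tau)^{-1}A(\tau)^{-1}.
\]
The time derivative of the second equation therefore reads
\begin{equation}\label{volt}
\mathcal A(t)\phi-\int_0^t\dv\bigl(h_0\mathcal K(t,\tau)\nabla\phi(\tau)\bigr)\,d\tau=h_0\phi+g_t-(J\phi_t)_t .
\end{equation}
The operator under the integral is bounded from $\mathcal W$ to $\mathcal W'$ and from $\mathcal W^l$ to $H^l$, and it is smooth in $(t,\tau)$. For a given right-hand side, the Volterra equation \eqref{volt} is thus uniquely solvable in either pair of spaces. If $\phi\in C^\infty([0,T];H^l)$, the right-hand side is in the same space, and so $\phi\in C^\infty([0,T];H^{l+1})$. By induction $\phi$ is smooth, and then so is $Y'$.
\end{proof}

\begin{lemma}\label{formal}
There are $U_i\in C^\infty(Q_T)$, $i\geq1$, with $U_i|_{t=0}=0$, such that $U^{[N]}=\sum_{i<N}\ep^iU_i$ satisfies $P^\ep(U^{[N]})=O(\ep^N)$ in $C^\infty$ for every $N\geq1$. If $u_1=0$, then $U_i=0$ for odd $i$.
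\end{lemma}

\begin{proof}
The case $N=1$ is \eqref{U0}. Suppose that $P^\ep(U^{[N]})=-\ep^N\mathbf f+O(\ep^{N+1})$. Since $P^0(U_0)=0$, Lemma \ref{lin} shows that $U_N$ must solve $\cL(U_0)U_N=\mathbf f$ with $\ep=0$. With $A=(DX)^\T DX$ this system is
\begin{equation}\label{hydro}
\begin{gathered}
AY'_t+W_0Y'-\nabla_y\phi=f_1',\qquad-\partial_3\phi=f_{1,3},\qquad\dv Y=f_2,\\
Y_3|_B=Jf_3,\qquad J\phi_t|_S+Y_N=Jf_4 .
\end{gathered}
\end{equation}

We first check that $f_2$, $f_3$ and $f_{1,3}$ vanish at $t=0$. For the first two this holds because $\eta^{[N]}|_{t=0}=\iota$. Let $\delta=\eta^{[N]}_t|_{t=0}-v_0$. At $t=0$ we have $P_1=(D\iota)^\T G\delta$, so $\delta'=O(\ep^N)$. The field $Z=(D\iota)^{-1}\delta$ satisfies $Z'=\delta'$, $\dv Z=\partial_tP_2$ and $Z_3|_B=\partial_tP_3$. Hence $\delta_3=O(\ep^N)$ as well. The third component of $P_1|_{t=0}$ is $\ep^2\delta_3=O(\ep^{N+2})$, as required.

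All equations in \eqref{hydro} except the last can now be solved with zero initial data. We find $\phi$ by integration in $y_3$ from $B$, then $Y'$ from an ordinary differential equation in $t$, and then $Y_3$ by integration in $y_3$. To this particular solution we add functions $\phi(t,y)$, $Y'(t,y)$ and $Y_3=-y_3\dv Y'$. For them $Y_N=-\dv(h_0Y')$, so the remaining problem is \eqref{2d}, which is solved by Lemma \ref{lin2d}.

If $u_1=0$, then $P^\ep$ is even in $\ep$. By induction $\mathbf f=0$ for odd $N$, and we take $U_N=0$.
\end{proof}

\paragraph{Compatibility at $t=0$.}
The time derivatives of a solution at $t=0$ are found from mixed boundary value problems. Let $M_0=(D\iota)^\T G\,D\iota$.

\begin{lemma}\label{mixed}
Let $r\geq1$, and let $\ep$ be small in terms of $r$. For $g=(g_1,\ldots,g_4)\in C^{r+5}$ the problem
\begin{equation}\label{mix}
M_0Z-\nabla\chi=g_1,\quad\dv Z=g_2\quad\mbox{in }\cD,\qquad Z_3|_B=g_3,\qquad\chi|_S=g_4
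\end{equation}
has a unique solution in $L^2\times H^1$, and $\|(Z,\chi)\|_{C^r}\leq\Lambda\|g\|_{C^{r+5}}$.
\end{lemma}

\begin{proof}
Subtracting $(0,0,g_3+\int_0^{y_3}g_2\,d\tau)$ from $Z$ and $g_4(y)$ from $\chi$, we reduce to the case $g_2=g_3=g_4=0$, with $g_1\in C^{r+4}$. Pass to the thin variables. There $M_0^{\pm1}$ have uniformly bounded derivatives, and $\dv(M_0^{-1}\nabla\,\cdot\,)$ is the Laplacian of the physical initial domain. The Lax--Milgram lemma gives a unique solution, with $\|Z\|\leq C\|g_1\|$. By Proposition \ref{edge}, $Z\in H^{r+3}$.

The operators $\tilde\partial_i=\partial_i+\ep(\partial_ih_0)\partial_3$, $i=1,2$, are tangent to $S$. Let $\alpha_3=0$ and $1\leq|\alpha|=s\leq r+2$. Then $\partial^\alpha Z$ is divergence-free and tangent to $B$, while $\tilde\partial^\alpha\chi$ vanishes on $S$. Hence $(\partial^\alpha Z,\nabla\tilde\partial^\alpha\chi)=0$. Substituting $\nabla\chi=M_0Z-g_1$, we get
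\[
\|\partial^\alpha Z\|\leq C\bigl(\ep\|D^sZ\|+\|Z\|_{s-1}+\|g_1\|_s\bigr).
\]
Also $\cR_s(Z)\leq C(\|Z\|_{s-1}+\|g_1\|_s)$. By \eqref{alg2} and induction on $s$, we have $\|Z\|_{r+2}\leq C\|g_1\|_{r+2}$. The Poincar\'e and Sobolev inequalities finish the proof.
\end{proof}

Denote by $\eta_{(j)}$ and $\varphi_{(j)}$ the prospective $j$th time derivatives of a solution at $t=0$. We start from $\eta_{(0)}=\iota$, $\varphi_{(0)}=0$ and $\eta_{(1)}=v_0$. By \eqref{v0}, these values make $P_1$, $P_2$, $P_3$, $\partial_tP_2$ and $\partial_tP_3$ vanish at $t=0$. For $j\geq1$ the conditions
\begin{equation}\label{rec}
\partial_t^jP_1=0,\qquad\partial_t^{j+1}P_2=0,\qquad\partial_t^{j+1}P_3=0,\qquad\partial_t^{j-1}P_4=0\qquad\mbox{at }t=0
\end{equation}
form a problem \eqref{mix} for $Z=(D\iota)^{-1}\eta_{(j+1)}$ and $\chi=\varphi_{(j)}$. Its data are polynomials in $\eta_{(i)}$ and $D\eta_{(i)}$, $1\leq i\leq j$, whose coefficients are smooth uniformly in $\ep$. Thus \eqref{rec} determines the time derivatives recursively.

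\begin{lemma}\label{approx}
Let $k,N\geq1$. For small $\ep$ there is $U^*\in C^{k+3}(Q_T)$ such that $U^*|_{t=0}=(\iota,0)$, $\partial_t^jP^\ep(U^*)|_{t=0}=0$ for $j\leq k$, and
\[
\|U^*-U^{[N]}\|_{C^{k+3}}+|P^\ep(U^*)|_0\leq C\ep^N .
\]
\end{lemma}

\begin{proof}
Let $N'>N$. The time derivatives of $U^{[N']}$ at $t=0$ satisfy \eqref{rec} up to $O(\ep^{N'})$. We also have $\eta_t^{[N']}|_{t=0}-v_0=O(\ep^{N'})$, by the proof of Lemma \ref{formal}. Subtract the two recursions and apply Lemma \ref{mixed} for $j=1,\ldots,k+1$. Each step costs six derivatives and a factor $\Lambda$, as long as the differences from the previous steps are at most $1$. Starting from a sufficiently high $C^r$ norm, we obtain
\[
\|U_{(j)}-\partial_t^jU^{[N']}|_{t=0}\|_{C^{k+3}}\leq C\ep^{N'-\kappa},\qquad j\leq k+1,
\]
where $U_{(j)}=(\eta_{(j)},\varphi_{(j)})$ and $\kappa$ depends only on $k$. We take $N'=N+\kappa+1$, so that the differences are indeed at most $1$ for small $\ep$, and put
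\[
U^*=U^{[N']}+\sum_{j=1}^{k+1}\frac{t^j}{j!}\bigl(U_{(j)}-\partial_t^jU^{[N']}|_{t=0}\bigr).\qedhere
\]
\end{proof}

\paragraph{Smoothing operators.}
Let $\varrho$ be a Schwartz function supported in $[0,\infty)$, with integral one and with all higher moments zero. Given $v$ vanishing in the past, we extend it by zero to $t<0$, and in space by Stein's extension operator \cite{St}. We then convolve with $\theta\varrho(\theta t)$ in time and with $\theta^2\varrho(\theta^2\,\cdot\,)$ in each space variable. The result $S_\theta v$ is smooth, vanishes in the past, and uses no values of $v$ with $t>T$. Taylor's formula gives, for even $l\leq k$,
\begin{equation}\label{smooth}
|S_\theta v|_l\leq C|v|_l,\qquad|S_\theta v|_{l,\theta}\leq C|v|_0,\qquad|v-S_\theta v|_l\leq C\theta^{l-k}|v|_k .
\end{equation}
Consequently, for even $k$,
\begin{equation}\label{interp}
|v|_{k,\theta}\leq C\bigl(|v|_0+\theta^{-k}|v|_k\bigr).
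\end{equation}
For derivatives of even weight this follows from \eqref{smooth}. For those of odd weight we use in addition Landau's inequality in $t$. The constants do not depend on $T$.

\paragraph{The iteration scheme.}
We use Moser's form of the iteration \cite{Mo} and write $P=P^\ep$. Given $m$ and $K$, put
\[
\beta=3m+80,\qquad k=4\beta .
\]
Let $\kappa$ be the exponent of $\Lambda$ in \eqref{tameest} for this $k$, rounded up to an integer. Define
\[
\theta_0=\ep^{-\kappa-K-1},\qquad\theta_{n+1}=\theta_n^{3/2},\qquad\lambda_n=\theta_n^{5/4}.
\]
Take $U^*$ from Lemma \ref{approx} with $N=\beta(\kappa+K+1)+1$. This choice is not circular: the constants $C$ may depend on $N$, but $\kappa$ does not. Set
\[
U^0=U^*,\qquad\cL(U^n)V^n=-P(U^n),\qquad U^{n+1}=U^n+S_{\theta_{n+1}}V^n .
\]
The corrections vanish to infinite order at $t=0$. So each $U^n$ has the right initial value, and $P(U^n)\in\mathcal C^k$ vanishes in the past.

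\paragraph{Inductive hypothesis.}
We prove that, for small $\ep$ and all $n$,
\[
(H_n)\qquad|P(U^n)|_0\leq\theta_n^{-\beta},\qquad|V^i|_0\leq\theta_i^{16-\beta}\quad\mbox{for }i<n .
\]
$(H_0)$ holds by the choice of $N$. Assume $(H_n)$. Since $\theta_i^{16-\beta}\leq\theta_{i+1}^{-2m-2}$, the second inequality in \eqref{smooth} gives
\[
|S_{\theta_{i+1}}V^i|_l\leq C_l\,\theta_{i+1}^{l-2m-2}\qquad\mbox{for all }l\mbox{ and all }i<n .
\]
Summation over $i$ yields, for small $\ep$,
\begin{equation}\label{close}
|U^n-U^*|_{2m}\leq\theta_0^{-1},\qquad|\partial^\gamma(U^n-U^*)|_{k,\theta_n}\leq1\quad\mbox{for }|\gamma|\leq3 .
\end{equation}
Hence $U^n$ satisfies \eqref{H1} and \eqref{H2} for every $\theta\geq\theta_n$, with $L$ independent of $n$ and $\ep$. In particular $|P(U^n)|_k\leq C\theta_n^k$, and \eqref{interp} gives
\begin{equation}\label{Pn}
|P(U^n)|_{k,\lambda_n}\leq C\bigl(\theta_n^{-\beta}+\theta_n^{-k/4}\bigr)\leq C\theta_n^{-\beta}.
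\end{equation}
Theorem \ref{tame} with $\theta=\lambda_n$ provides $V^n$, and
\begin{equation}\label{Vn}
|V^n|_{k-12,\lambda_n}\leq C\ep^{-\kappa}\theta_n^{15-\beta}\leq\theta_n^{16-\beta}.
\end{equation}

\paragraph{Estimate of the errors.}
By Lemma \ref{lin}, $P(U^{n+1})=e_n'+e_n''+e_n'''$, where
\begin{gather*}
e_n'=P(U^{n+1})-P(U^n)-P'(U^n)S_{\theta_{n+1}}V^n,\\
e_n''=P'(U^n)(S_{\theta_{n+1}}V^n-V^n),\qquad e_n'''=R(P(U^n),Y^n),
\end{gather*}
and $Y^n$ is the good unknown of $V^n$. The operators $P$ and $R$ contain only first derivatives, which have weight at most two. From \eqref{smooth}, \eqref{Pn} and \eqref{Vn} we get
\begin{align*}
|e_n'|_0&\leq C|V^n|_2^2\leq C\lambda_n^4\theta_n^{32-2\beta}=C\theta_n^{37-2\beta},\\
|e_n''|_0&\leq C\theta_{n+1}^{14-k}|V^n|_{k-12}\leq C\theta_{n+1}^{14-k}\lambda_n^{k-12}\theta_n^{16-\beta}=C\theta_n^{22-2\beta},\\
|e_n'''|_0&\leq C|P(U^n)|_2|V^n|_2\leq C\lambda_n^4\theta_n^{16-2\beta}=C\theta_n^{21-2\beta}.
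\end{align*}
Therefore
\begin{equation}\label{step}
|P(U^{n+1})|_0\leq C\theta_n^{37-2\beta}.
\end{equation}
Since $\beta\geq80$ and $\theta_0$ is large, the right-hand side is at most $\theta_n^{-3\beta/2}=\theta_{n+1}^{-\beta}$. This proves $(H_{n+1})$.

\paragraph{Proof of Theorem \ref{main}(ii).}
The bounds that led to \eqref{close} show that $U^n$ converges in $\mathcal C^{2m}\subset C^m(Q_T)$. The limit $U^\ep$ solves \eqref{prob}, and $\|U^\ep-U^*\|_{C^m}\leq C\theta_0^{-1}\leq C\ep^K$. Together with Lemmas \ref{formal} and \ref{approx}, this gives \eqref{expansion} and the statement on odd terms.

For uniqueness we fix $\ep$ and let the constants depend on it. Let $\widetilde U\in C^{12}(Q_T)$ be another solution, and put $V=\widetilde U-U^\ep$. Both solutions satisfy \eqref{rec} for $j\leq10$. By the uniqueness in Lemma \ref{mixed}, the extension of $V$ by zero to $t<0$ is of class $C^{10}$.

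In the rest of the proof all norms are taken over $(-\infty,\tau]\times\cD$, and $n(\tau)=\|V\|_{L^2}$. Since both residuals vanish, Lemma \ref{lin} and Taylor's formula give $\cL(U^\ep)V=\mathbf f$ with $\|\mathbf f\|_{C^2}\leq C\|V\|_{C^3}^2$. Estimate \eqref{energy}, together with \eqref{lift} and \eqref{red}, gives $n(\tau)\leq C\|\mathbf f\|_{C^2}$. By the Gagliardo--Nirenberg inequality in four variables,
\[
\|V\|_{C^3}\leq C\|V\|_{L^2}^{7/12}\|V\|_{C^{10}}^{5/12}.
\]
Hence $n(\tau)\leq Cn(\tau)^{7/6}$, with $C$ independent of $\tau\leq T$. The function $n$ is continuous and $n(0)=0$, so $n\equiv0$.\hfill$\Box$

\section{The shoreline problem for the limit system}\label{s5}

It remains to prove Theorem \ref{main}(i). Let $X$ and $\varphi$ be functions of $(t,y)$ with $|DX-I|\leq1/2$. Put $J=\det DX$, $A=(DX)^\T DX$ and $U=((X,b(X)+y_3/J),\varphi)$. For such a state and for $\ep=0$, the residuals $P_2$, $P_3$ and the third component of $P_1$ vanish identically. What is left of $P^0(U)$ is
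\[
\bar P(X,\varphi)=\Bigl((DX)^\T X_t-\nabla\varphi-u_0,\ \ \varphi_t-\tfrac12|X_t|^2+b(X)+h_0/J\Bigr).
\]
The equation $\bar P=0$ with $(X,\varphi)|_{t=0}=({\rm id},0)$ implies \eqref{svl}.

By Lemma \ref{lin}, a perturbation within this class of states satisfies $\dv Y=0$ and $Y_3|_B=0$. Hence $Y_N=-\dv(h_0Y')$. Also $a=1/J$. So the derivative of $\bar P$ is the sum of a term of the form \eqref{R} and the operator
\[
\bar\cL V=\bigl(AY_t'+W_0Y'-\nabla\phi,\ \ \phi_t-J^{-1}\dv(h_0Y')\bigr).
\]

\begin{proposition}\label{tame2d}
Let $T\leq1$ and $k\geq14$. Let $(X,\varphi)$ be smooth and satisfy $|DX-I|\leq1/2$ and the bounds \eqref{H2}. For smooth $\mathbf f$ vanishing in the past, the equation $\bar\cL V=\mathbf f$ has a unique smooth solution vanishing in the past. It satisfies \eqref{tameest} with a constant $C(k,L)$, independent of $T$, in place of $\Lambda$.
\end{proposition}

\begin{proof}
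We remove the first source term by solving an ordinary differential equation for $Y'$. This leaves system \eqref{2d}, with $|g|_{k-2,\theta}\leq C\theta^2|\mathbf f|_{k,\theta}$. Lemma \ref{lin2d} gives a solution, and the energy \eqref{en2d} shows that it is unique. Normalize $|g|_{k-2,\theta}\leq1$, and put $n_l(\phi)=\|\phi\|_{H^l(\cO)}+\|h_0\nabla\phi\|_{H^l(\cO)}$. We claim that
\begin{equation}\label{goal2}
n_l(\partial_t^j\phi)\leq C\theta^{j+2l+1},\qquad j+2l\leq k-3 .
\end{equation}
For $i\geq1$ we have $|\partial_t^iA|+|\partial_t^iJ|\leq C\theta^{i-1}$. By induction on $j$ and Gronwall's lemma, the energy \eqref{en2d} is at most $C\theta^{2j}$ for $j\leq k-2$. With the first equation in \eqref{2d}, this proves \eqref{goal2} for $l=0$.

For any matrix function $H$, Leibniz's rule gives
\begin{equation}\label{leib}
\|\dv(h_0H\nabla\phi)\|_{H^l}\leq C\sup_{{\rm supp}\,\phi}|H|\;n_{l+1}(\phi)+C\sum_{i\leq l}\|H\|_{C^{l+1-i}}\,n_i(\phi).
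\end{equation}
For a constant matrix $A$, the theorem of Baouendi and Goulaouic gives $n_{l+1}(\phi)\leq C\|\mathcal A\phi\|_{H^l}$, uniformly over compact sets of positive matrices. The Lipschitz norm of our $A$ is bounded in terms of $L$. We can therefore freeze $A$ on a partition of unity that does not depend on $\theta$, and absorb the leading error by \eqref{leib}. The result is
\[
n_{l+1}(\phi)\leq C\|\mathcal A(t)\phi\|_{H^l}+C\sum_{i\leq l}\theta^{2(l+1-i)}n_i(\phi).
\]
We apply this inequality to \eqref{volt} and to its time derivatives. The matrices $\Gamma^{\pm1}$ are bounded in $|\cdot|_{k,\theta}$ by Gronwall's lemma, so the integral term is estimated by \eqref{leib}. The step from $l$ to $l+1$ in \eqref{goal2} now follows from Gronwall's lemma for $j=0$, and by induction on $j$ for $j\geq1$.

By Sobolev's inequality, $|(\phi,\nabla\phi)|_{k-9,\theta}\leq C\theta^7$. The first equation in \eqref{2d} gives the same bound for $Y'$, and \eqref{tameest} follows.
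\end{proof}

\paragraph{Proof of Theorem \ref{main}(i).}
The equation $\bar P=0$ expresses $X_t$ and $\varphi_t$ through space derivatives, so it determines a formal power series in $t$. By Borel's lemma there is a smooth pair $U^*=(X^*,\varphi^*)$ with the right initial value, such that $\bar P(U^*)$ vanishes to infinite order at $t=0$.

We run the iteration of Section \ref{s4} for $\bar P$, with $m=12$ and with Proposition \ref{tame2d} in place of Theorem \ref{tame}. The constants do not depend on $T$. We first fix a large $\theta_0$. We then take $T$ so small that $|\bar P(U^*)|_0\leq\theta_0^{-\beta}$ and $|DX^*-I|\leq1/4$. The iteration converges to a solution of $\bar P=0$.

To see that this solution is smooth, note that the iterates satisfy \eqref{H2} with $\theta=\theta_n$ for every $k$, with $L$ depending on $k$. Suppose that $|\bar P(U^n)|_0\leq C\theta_n^{-\beta'}$ for all $n$ and some integer $\beta'\geq\beta$. The proof of \eqref{step} with $k=4\beta'$ gives
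\[
|\bar P(U^{n+1})|_0\leq C\theta_n^{37-2\beta'}\leq C\theta_{n+1}^{-\beta'-1}.
\]
Thus the residuals, and with them $|V^n|_0$, decay faster than any power of $\theta_n$. By \eqref{smooth} the iterates converge in $C^\infty$. After decreasing $T$, each $X(t,\cdot)$ is an embedding. This completes the proof of Theorem \ref{main}.\hfill$\Box$

\end{document}
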